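\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\newtheorem{cor}{Corollary}
\newtheorem*{lem}{Lemma}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\def\real{{\mathbb R}}
\def\D{{\mathcal D}}
\def\HH{{\mathcal H}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\def\step#1{\medskip\noindent$\underline{\text{Step #1}}$.\enspace}
\begin{document}

\title{The sharp Sobolev inequality for gradient fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The best constant and all extremal functions for the second-order Sobolev
inequality $\|\nabla f\|_{2n/(n-2)}\le C\|\Delta f\|_2$ on $\real^n$ are found
for every $n\ge4$. The extremals are radial for $n\ge5$ and are M\"obius images
of a radial function for $n=4$. Radial functions are not optimal for $n=3$.
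The method also gives sharp $L^p$ bounds for the trace-free Hessian and a sharp
div-curl inequality.
\end{abstract}
\maketitle

An inequality for scalar functions can be applied to the length of a gradient,
but the constant obtained in this way takes no account of the fact that a
gradient has no curl. To recover what is lost one must estimate a Riesz
potential whose kernel is vector-valued, and for such kernels symmetrization is
not available. Beckner \cite{Be} solved this problem for Pitt's inequality,
where both sides are quadratic. Spherical harmonics then reduce the question to
convolution on $\real_+$, and the optimal harmonic is not always the constant
one.

This paper treats the critical Sobolev exponent, where spherical harmonics no
longer decouple. The problem is to find the largest $A$ for which
\begin{equation}\label{problem}
A\Big(\int_{\real^n}|\nabla f|^{\frac{2n}{n-2}}\,dx\Big)^{\frac{n-2}n}
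\le\int_{\real^n}|\Delta f|^2\,dx .
\end{equation}
Two known results form the background.

\begin{known}[Hardy-Rellich inequality \cite{Be}, \cite{TZ}]\label{thmA}
For $n\ge3$ the best constant in
$$h_n\int_{\real^n}|\nabla f|^2|x|^{-2}\,dx\le\int_{\real^n}|\Delta f|^2\,dx$$
has the radial value $h_n=n^2/4$ when $n\ge5$, while $h_4=3$ and $h_3=25/36$.
\end{known}

\begin{known}[Sobolev's inequality \cite{Au1}, \cite{T1}]\label{thmB}
Let $1<p<n$ and $q=np/(n-p)$. The best constant $\sigma_p$ in
$\sigma_p\|\phi\|_q\le\|\nabla\phi\|_p$ is attained by
$$U(y)=c\,(1+|y|^{p'})^{-(n-p)/p},\qquad \|U\|_q=1 .$$
In particular $\sigma_2^2=\pi n(n-2)[\Gamma(n/2)/\Gamma(n)]^{2/n}$.
\end{known}

Inequality \eqref{problem} is the basic unweighted case of Lin's higher-order
inequalities \cite{Lin}, and Theorem~\ref{thmB} applied to $|\nabla f|$ gives it
with $A=\sigma_2^2$. We know of no earlier determination of the best constant in
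any dimension. Lieb's theorem \cite{Lieb} gives the sharp bound for $f$ itself,
where the kernel is positive. Talenti's comparison theorem \cite{T2} reduces
estimates of $\|\nabla f\|_q$ in terms of $\Delta f$ to radial functions, but
only for $q\le2$. The closest result beyond $q=2$ is due to Seo \cite{Seo}, who
obtains the sharp form of $\|\nabla f\|_{2n/(n-1)}\le C\|\Delta f\|_{2n/(n+1)}$
for $n=2,3,4$ from a conformally invariant inequality for the Dirac operator.

For $n\ge5$ our argument builds on the mass transport proof of
Theorem~\ref{thmB} by Cordero-Erausquin, Nazaret and Villani \cite{CNV}, and on
Serre's idea \cite{Se} of pairing a transport map with a field of positive
matrices. The new ingredient is a matrix, built from $\nabla f$, whose divergence
involves only the trace-free part of the Hessian. For $n=4$ the problem is
conformally invariant and a different proof is needed. There we work on the level
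sets of $f$, using the second variation method of Frank and Lieb \cite{FL}.

Functions are real-valued, matrices carry the Hilbert-Schmidt norm, and $\omega$
is the area of $S^{n-1}$. Let $\D^p$ be the space of vector fields
$v\in L^{np/(n-p)}(\real^n;\real^n)$ whose Jacobian matrix
$Dv=(\partial_jv_i)$ lies in $L^p$, and let $\HH=\{f:\nabla f\in\D^2\}$.
Integration by parts and approximation give
\begin{equation}\label{null}
\int_{\real^n}\tr\big[(Dv)^2\big]\,dx=\int_{\real^n}(\dv v)^2\,dx ,
\qquad v\in\D^2 .
\end{equation}
Thus $\|D^2f\|_2=\|\Delta f\|_2$ on $\HH$. Since $\Delta C_c^\infty$ is dense in
$L^2$, the Laplacian identifies $\HH$ modulo constants with $L^2$, and
$C_c^\infty$ is dense in this space.

\section{Sobolev's inequality with gradient terms}

\begin{thm}\label{main}
Let $n\ge4$ and $q=2n/(n-2)$. For $f\in\HH$
\begin{gather}
A_n\Big(\int_{\real^n}|\nabla f|^q\,dx\Big)^{2/q}
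\le\int_{\real^n}|\Delta f|^2\,dx ,\label{sharp}\\
\noalign{\vskip4pt}
A_n=\Big(\frac n{n-2}\Big)^{2-\frac2n}\sigma_2^2
=\frac{\pi n^3}{n-2}\Big[\frac{(n-2)\,\Gamma(n/2)}{n\,\Gamma(n)}\Big]^{2/n}.
\notag
\end{gather}
Equality holds for the radial function $f_0$ defined by
$$\nabla f_0(x)=x\,(1+|x|^q)^{-(n-2)/2}.$$
For $n\ge5$ equality holds exactly for the functions
$c_1f_0(\lambda(x-x_0))+c_2$, where $\lambda>0$. For $n=4$ it holds exactly for
these functions and the functions
\begin{equation}\label{bipolar}
c_1\arctan\Big(\lambda\frac{|x-x_0|^2}{|x-x_1|^2}\Big)+c_2 ,\qquad x_0\ne x_1 .
\end{equation}
\end{thm}

\noindent
Three comments on the statement:
\begin{itemize}
\item[(a)] for $n=3$ the number $A_3$ is the best constant among radial
functions, but \eqref{sharp} is false;
\item[(b)] the dimensions in which all extremals are radial are the same as those
in which Theorem~\ref{thmA} has the radial constant;
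\item[(c)] $|\nabla f_0|$ vanishes at the origin and is largest on a sphere, so it
is not symmetric decreasing.
\end{itemize}

The theorem can be restated as a Pitt inequality with an arbitrary weight, as a
bound for a vector-valued potential, and as a strengthening of
Theorem~\ref{thmB}.

\begin{thm}\label{forms}
Let $n\ge4$, $q=2n/(n-2)$ and $q'=2n/(n+2)$. For $V\in L^{n/2}$, $f$ in the
Schwartz class and $h\in L^2$
\begin{gather}
\int_{\real^n}V|\nabla f|^2\,dx\le\frac{16\pi^4}{A_n}\,\|V\|_{n/2}
\int_{\real^n}|y|^4|\widehat f(y)|^2\,dy ,\label{pitt}\\
\noalign{\vskip4pt}
\Big\|\int_{\real^n}\frac{x-y}{|x-y|^n}\,h(y)\,dy\Big\|_q
\le\omega A_n^{-1/2}\|h\|_2 ,\label{riesz}
\end{gather}
where $\widehat f(y)=\int e^{2\pi ixy}f(x)\,dx$. Moreover
$A_n^{1/2}=\sigma_{q'}$, and
\begin{equation}\label{dual}
\sigma_{q'}\|\phi\|_2\le\|F\|_{q'}\quad\text{whenever }\
\phi\in L^2,\ F\in L^{q'},\ \Delta\phi=\dv F .
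\end{equation}
All three constants are sharp.
\end{thm}

By \eqref{dual}, Sobolev's inequality with exponent $2n/(n+2)$ keeps its sharp
constant when any divergence-free field is added to $\nabla\phi$.

In this section we treat radial functions, prove (a), and deduce
Theorem~\ref{forms} from Theorem~\ref{main}. Inequality \eqref{sharp} is proved
in Section~2 for $n\ge5$ and in Section~3 for $n=4$. The cases of equality are
settled in Section~4.

\step{1} \emph{Radial functions, $n\ge3$.}
By a theorem of Sz.-Nagy \cite{SN}, for $\mu>0$ the quotient
$\int(w'^2+\mu^2w^2)\,d\tau/\|w\|_q^2$ on $H^1(\real)$ is minimized exactly by
the nonzero multiples of the translates of
$[\cosh((q-2)\mu\tau/2)]^{-2/(q-2)}$. By scaling, the minimum is proportional to
$\mu^{1+2/q}=\mu^{2-2/n}$. The substitution $\phi=|x|^{1-n/2}w(\ln|x|)$
identifies the case $\mu=(n-2)/2$ with Theorem~\ref{thmB} for radial functions and
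$p=2$. Taking $\mu=n/2$ we therefore obtain the sharp inequality
\begin{equation}\label{oned}
A_n\Big(\omega\int_\real|w|^q\,d\tau\Big)^{2/q}
\le\omega\int_\real\Big(w'^2+\frac{n^2}4w^2\Big)\,d\tau .
\end{equation}
If $f\in\HH$ is radial, then $\nabla f=|x|^{-n/2}w(\ln|x|)\,x$ with
$w\in H^1(\real)$, and $\Delta f=|x|^{-n/2}(w'+\frac n2w)$. So \eqref{oned} is
exactly \eqref{sharp} for radial functions, and its extremals correspond to
$c_1f_0(\lambda x)+c_2$.

\step{2} \emph{Failure for $n=3$.}
Take $U$ from Theorem~\ref{thmB} with $p=2$, and let $f_j\in\HH$ solve
$\Delta f_j=\partial_jU$ for $1\le j\le n$. Then
$\|\Delta f_1\|_2^2=\sigma_2^2/n$. The function $\sum_j\partial_jf_j-U$ is
harmonic and lies in $L^q$, so it vanishes. By H\"older's inequality and symmetry
$$\|\nabla f_1\|_q\ge\int U^{q-1}\partial_1f_1\,dx=\frac1n .$$
Hence the best constant in \eqref{problem} is at most $n\sigma_2^2$. For $n=3$
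this is less than $A_3=3^{4/3}\sigma_2^2$.

\step{3} \emph{Proof of Theorem~\ref{forms}.}
The supremum of the left side of \eqref{pitt} over $\|V\|_{n/2}=1$ is
$\|\nabla f\|_q^2$. If $h=\Delta f$, the integral in \eqref{riesz} is
$\omega\nabla f$. By density, both inequalities are equivalent to \eqref{sharp}.
For $\phi$ and $F$ as in \eqref{dual} and $f\in C_c^\infty$
$$\int\phi\,\Delta f\,dx=-\int F\cdot\nabla f\,dx
\le\|F\|_{q'}\|\nabla f\|_q\le A_n^{-1/2}\|F\|_{q'}\|\Delta f\|_2 .$$
This extends to $f\in\HH$ and gives $A_n^{1/2}\|\phi\|_2\le\|F\|_{q'}$. There is
equality throughout for $f=f_0$, $\phi=\Delta f_0=n(1+|x|^q)^{-n/2}$ and
$F=\nabla\phi$, because $\nabla\phi$ is then a negative multiple of
$|\nabla f_0|^{q-2}\nabla f_0$. Thus $A_n^{1/2}$ is the best constant even for
$F=\nabla\phi$, which means that $A_n^{1/2}=\sigma_{q'}$.

\section{Trace-free iterated gradients}

In this section $n\ge2$, $1<p<n$, and
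$$q=\frac{np}{n-p},\qquad a=\frac n{n-p},\qquad
\gamma=\frac{p(n-1)}{n-p},\qquad b_\pm=\frac{n-1}{n-p}\pm\frac1n .$$
We shall use the relations
\begin{equation}\label{exponents}
\gamma+\frac qn=(\gamma-1)p'=ap=n(a-1)=q,\qquad
\gamma-\frac pn(\gamma-1)=p .
\end{equation}
For $v\in\D^p$ write
$$Dv=E+\frac{\dv v}n\,I+\Omega ,$$
with $E$ symmetric and trace-free and $\Omega$ antisymmetric. Put $g=|v|$. Where
$g>0$, let $\nu=v/g$ and $P=I-\nu\otimes\nu$, and split $E$ into the parts
$$e=\nu\cdot E\nu,\qquad z=PE\nu,\qquad N=PEP+\frac e{n-1}P .$$
The matrix $N$ is trace-free on $\nu^\perp$, so that
\begin{equation}\label{split}
\frac{n-1}n|E|^2=e^2+\frac{2(n-1)}n|z|^2+\frac{n-1}n|N|^2 .
\end{equation}
Finally let
$$W=e\,\nu+b_-z-b_+\Omega\nu$$
where $g>0$, and $W=0$ elsewhere.

\begin{thm}\label{transport}
For every $v\in\D^p$
\begin{equation}\label{master}
\frac{n-1}n\,a^{1-1/n}\sigma_p\,\|v\|_q\le\|W\|_p .
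\end{equation}
Equality holds for $v_0(x)=x\,(1+|x|^{ap'})^{-(n-p)/p}$, and for this field $z$,
$N$ and $\Omega$ vanish.
\end{thm}

\begin{proof}
Normalize $\|v\|_q=1$.

\step{1}
Define
$$M=g^\gamma\Big(I-\frac pn\,\nu\otimes\nu\Big),$$
with $M=0$ where $v=0$. This matrix is positive semidefinite, and
$\det M=g^{n\gamma}/a$. It is a $C^1$ function of $v$, homogeneous of degree
$\gamma>1$, and $g^{\gamma-1}\in L^{p'}$. Hence $M\in W^{1,1}_{\rm loc}$, its
derivatives vanish almost everywhere on $\{g=0\}$, and on $\{g>0\}$
$$\dv M=g^{\gamma-1}\Big[\gamma\nabla g-\frac pn
\big((\gamma-2)(\nu\cdot\nabla g)\,\nu+(Dv)\nu+(\dv v)\,\nu\big)\Big].$$
With $d=\dv v$ we have
$$\nabla g=(Dv)^T\nu=\Big(e+\frac dn\Big)\nu+z-\Omega\nu,\qquad
(Dv)\nu=\Big(e+\frac dn\Big)\nu+z+\Omega\nu .$$
By \eqref{exponents} the coefficient of $\nu$ in the bracket is
$$\Big(\gamma-\frac pn(\gamma-1)\Big)\Big(e+\frac dn\Big)-\frac pn\,d=pe .$$
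The factor $p/n$ in $M$ was chosen to make $d$ cancel here. The remaining terms
are $(\gamma-\frac pn)z-(\gamma+\frac pn)\Omega\nu$, and so
\begin{equation}\label{divM}
\dv M=p\,g^{\gamma-1}W .
\end{equation}

\step{2}
By the theorem of Brenier and McCann (\cite{Br}, \cite{Mc1}, \cite{Mc2}) there is
a convex function $\Phi:\real^n\to(-\infty,\infty]$ whose gradient $T$ carries
$g^q\,dx$ to $U^q\,dy$. Almost every point of $\{g>0\}$ is interior to the set
where $\Phi$ is finite, and the Monge-Amp\`ere equation
$$g^q=U(T)^q\det D^2\Phi$$
holds almost everywhere on $\{g>0\}$. Here $D^2\Phi$ is the Hessian in the sense
of Alexandrov. Integrals containing $T$ or $D^2\Phi$ are taken over $\{g>0\}$.
The arithmetic-geometric mean inequality, applied to the eigenvalues of
$M^{1/2}D^2\Phi\,M^{1/2}$, gives
$$\tr(MD^2\Phi)\ge n(\det M\det D^2\Phi)^{1/n}=na^{-1/n}g^q\,U(T)^{-q/n}.$$
Integration yields
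\begin{equation}\label{lower}
na^{-1/n}\int U^\gamma\,dy\le\int\tr(MD^2\Phi)\,dx .
\end{equation}
The transport property also gives
\begin{equation}\label{moment}
\|g^{\gamma-1}T\|_{p'}=\Big(\int|y|^{p'}U^q\,dy\Big)^{1/p'}=:K<\infty .
\end{equation}

\step{3}
We claim that
\begin{equation}\label{parts}
\int\tr(MD^2\Phi)\,dx\le-\int\dv M\cdot T\,dx .
\end{equation}
For large $R$ the function $\Phi_R(x)=\inf_{x'}[\Phi(x')+R|x-x'|]$ is finite,
convex and $R$-Lipschitz on $\real^n$. It agrees with $\Phi$ wherever $\Phi$ has a
subgradient of length at most $R$. In particular it agrees with $\Phi$ near any
interior point of differentiability at which $|T|<R$. It follows that
$|\nabla\Phi_R|\le|T|$ almost everywhere on $\{g>0\}$.

Let $\zeta_k(x)=\zeta(x/k)$, where $\zeta\in C_c^\infty$, $0\le\zeta\le1$ and
$\zeta=1$ on the unit ball. The distributional Hessian of $\Phi_R$ is a positive
semidefinite matrix of measures, with absolutely continuous part $D^2\Phi_R$.
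Test it against mollifications of $\zeta_kM$, which are positive semidefinite and
converge in $W^{1,1}$. Fatou's lemma gives
$$\int_{\{|T|<R\}}\zeta_k\tr(MD^2\Phi)\,dx
\le-\int(\zeta_k\dv M+M\nabla\zeta_k)\cdot\nabla\Phi_R\,dx .$$
The term containing $\nabla\zeta_k$ is at most
$K\|\nabla\zeta\|_n\|g\|_{L^q(|x|>k)}$ in absolute value, and this tends to zero
as $k\to\infty$. By \eqref{divM} and \eqref{moment}, $|\dv M|\,|T|$ is
integrable. Letting $k\to\infty$ and then $R\to\infty$ proves \eqref{parts}.

\step{4}
From \eqref{divM}--\eqref{parts} and H\"older's inequality,
$$na^{-1/n}\int U^\gamma\,dy\le pK\|W\|_p .$$
Since $|\nabla U|^p$ is a multiple of $|y|^{p'}U^q$,
$$n\int U^\gamma\,dy=-\gamma\int U^{\gamma-1}\,y\cdot\nabla U\,dy
=\gamma K\|\nabla U\|_p=\gamma K\sigma_p .$$
As $\gamma/p=a(n-1)/n$, this proves \eqref{master}.

For the case of equality, let $r=|x|$ and $T=r^{a-1}x$. This is the gradient of a
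convex $C^2$ function, and $\det DT=ar^q$. Hence $T$ is the transport map for
$v=a^{1/q}U(T)\,x$, which is a multiple of $v_0$. Here $\nu=x/r$ and
$$M\,DT=g^\gamma r^{a-1}\Big(I-\frac pn\nu\otimes\nu\Big)
\big(I+(a-1)\nu\otimes\nu\big)=g^\gamma r^{a-1}I ,$$
so \eqref{lower} is an equality. The same cutoffs as in Step~3 show that
\eqref{parts} is an equality. Writing $v=h(r)x$, we find
$E=rh'(\nu\otimes\nu-I/n)$. Thus $z$, $N$ and $\Omega$ vanish, and $W$ is a
negative multiple of $r^{ap'}(1+r^{ap'})^{-n/p}\nu$. Since $app'=q+ap'$, the
function $|W|^p$ is a multiple of $g^q|T|^{p'}$. So H\"older's inequality is an
equality as well.
\end{proof}

For a gradient, $\Omega=0$ and $E$ is the trace-free Hessian. By \eqref{split},
on $\{g>0\}$
\begin{equation}\label{defect}
\frac{n-1}n|E|^2-|W|^2=\Big(\frac{2(n-1)}n-b_-^2\Big)|z|^2+\frac{n-1}n|N|^2 .
\end{equation}
The right side is nonnegative if $b_-^2\le2-2/n$, and it vanishes for $v_0$. This
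gives second-order inequalities with explicit extremals for a whole interval of
exponents.

\begin{cor}\label{cor1}
Let $n\ge2$ and
$$1<p\le p_n=n-\frac{n-1}{\frac1n+\sqrt{2-\frac2n}}\ .$$
If $\nabla f\in\D^p$, then
$$\sqrt{\frac{n-1}n}\,\Big(\frac n{n-p}\Big)^{1-\frac1n}\sigma_p\,
\|\nabla f\|_{\frac{np}{n-p}}\le\Big\|D^2f-\frac{\Delta f}n\,I\Big\|_p ,$$
with equality for $\nabla f=v_0$.
\end{cor}

\noindent
Note that $p_4<2<p_5$ and that $p_n/n\to1-1/\sqrt2$.

Now take $p=2$ and $n\ge5$, and put $\kappa=2(n-1)/n$. Then
\begin{equation}\label{five}
b_-^2=\Big(1+\frac2{n(n-2)}\Big)^2\le\Big(\frac{17}{15}\Big)^2<\frac85\le\kappa .
\end{equation}
Because the inequality is strict, the condition $\Omega=0$ can be replaced by a
finite penalty.

\begin{cor}\label{cor2}
For $n\ge5$ and every $v\in\D^2$
\begin{gather}
A_n\|v\|_{2n/(n-2)}^2\le\int_{\real^n}\big[(\dv v)^2+\Lambda_n|\Omega|^2\big]\,dx ,
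\label{divcurl}\\
\Lambda_n=\frac n{n-1}\Big(1+\frac{b_+^2}{\kappa-b_-^2}\Big),\notag
\end{gather}
with equality for $v=\nabla f_0$. In particular \eqref{sharp} holds for $n\ge5$.
\end{cor}

\begin{proof}
By the Cauchy-Schwarz inequality
$$|b_-z-b_+\Omega\nu|^2\le\kappa|z|^2
+\frac{\kappa b_+^2}{\kappa-b_-^2}\,|\Omega\nu|^2 .$$
Also $|\Omega\nu|^2\le|\Omega|^2/2$, and both $z$ and $\Omega\nu$ are orthogonal
to $\nu$. So \eqref{split} gives
$$|W|^2\le\frac{n-1}n\Big(|E|^2+\frac{b_+^2}{\kappa-b_-^2}|\Omega|^2\Big).$$
Identity \eqref{null} says that
$\int|E|^2=\frac{n-1}n\int(\dv v)^2+\int|\Omega|^2$. Therefore $\|W\|_2^2$ is at
most $(\frac{n-1}n)^2$ times the right side of \eqref{divcurl}. Now apply
Theorem~\ref{transport}. Every step is an equality for $v_0=\nabla f_0$.
\end{proof}

\begin{rem}
With $2$ in place of $\Lambda_n$, the right side of \eqref{divcurl} is
$\|Dv\|_2^2$. The best constant is then $\sigma_2^2$, and it is attained by fields
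of constant direction. Since $\Lambda_n=2+8/n+O(n^{-2})$, in high dimensions a
small extra cost for the curl already makes the radial field optimal.
\end{rem}

\section{Conformal invariance in four dimensions}

For $n=4$ and $p=2$ one has $b_-^2=25/16>3/2=\kappa$, so the argument above does
not reach the sharp constant. In this dimension both $\int|\nabla f|^4\,dx$ and
$\int|\Delta f|^2\,dx$ are unchanged when $f$ is composed with a M\"obius
transformation, the second being the quadratic form of the Paneitz operator. We
use an inequality on level sets which has the same invariance.

For a smooth compact hypersurface $\Sigma\subset\real^4$ without boundary, let $H$
be the trace of the second fundamental form and $B_0$ its trace-free part. Define
$$Q_\Sigma(\phi)=\int_\Sigma\Big[8|\nabla_\Sigma\phi|^2
+\Big(\frac23H^2+|B_0|^2\Big)\phi^2\Big].$$

\begin{lem}
For smooth positive $\phi$ on $\Sigma$
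\begin{equation}\label{surface}
Q_\Sigma(\phi)\ge6(2\pi^2)^{2/3}\Big(\int_\Sigma\phi^6\Big)^{1/3}.
\end{equation}
If equality holds, then $\Sigma$ is connected, $B_0=0$, and $\phi^4$ times the
induced metric is the metric of a round $3$-sphere.
\end{lem}

\begin{proof}
We follow the method of \cite{FL}. Since $s\mapsto s^{1/3}$ is strictly
subadditive, we may assume that $\Sigma$ is connected. Let $\lambda$ be the
infimum of $Q_\Sigma(\phi)/\|\phi\|_6^2$. By Aubin's theorem \cite{Au2}, which
applies to any smooth potential on a closed $3$-manifold, this infimum is attained
by a smooth positive function if $\lambda<6(2\pi^2)^{2/3}$. It therefore suffices
to consider a positive minimizer $\phi$ with $\int\phi^6=1$, and to show that
$\lambda=6(2\pi^2)^{2/3}$ and that the last assertion of the lemma holds.

By the Gauss equation the potential in $Q_\Sigma$ is $R_\Sigma+2|B_0|^2$, where
$R_\Sigma$ is the scalar curvature. The operator $-8\Delta_\Sigma+R_\Sigma$ is the
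conformal Laplacian, and $|B_0|^2$ is multiplied by $\rho^{-2}$ when the ambient
metric is multiplied by $\rho^2$. So the problem is invariant under conformal
changes of the ambient metric, with $\phi$ replaced by $\rho^{-1/2}\phi$. Move
$\Sigma$ conformally into the unit sphere $S^4\subset\real^5$. There the Gauss
equation gives
\begin{equation}\label{onsphere}
\lambda=Q_\Sigma(\phi)=\int_\Sigma\Big[8|\nabla_\Sigma\phi|^2
+\Big(6+\frac23H^2+|B_0|^2\Big)\phi^2\Big],
\end{equation}
where $H$ and $B_0$ now refer to $S^4$.

By Hersch's lemma (\cite{He}, \cite{LY}), a probability measure on $S^4$ without
atoms can be moved by a M\"obius transformation so that its center of mass is the
origin. We may thus assume that $\int_\Sigma\phi^6X_j=0$ for the five coordinate
functions $X_j$. The second variation at $\phi$ and the Euler-Lagrange equation
give, in turn,
$$5\lambda\int_\Sigma\phi^6X_j^2\le Q_\Sigma(\phi X_j)
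=\lambda\int_\Sigma\phi^6X_j^2+8\int_\Sigma\phi^2|\nabla_\Sigma X_j|^2 .$$
Since $\sum X_j^2=1$ and $\sum|\nabla_\Sigma X_j|^2=3$, summation yields
$\lambda\le6\int_\Sigma\phi^2$. Comparison with \eqref{onsphere} shows that $\phi$
is constant and that $H$ and $B_0$ vanish. Hence $\Sigma$ is a great sphere and
$\lambda=6(2\pi^2)^{2/3}$.
\end{proof}

\begin{proof}[Proof of \eqref{sharp} for $n=4$]
By density we may assume that $f$ is smooth on $S^4=\real^4\cup\{\infty\}$. Put
$g=|\nabla f|$, and where $g>0$ put $\nu=\nabla f/g$ and $g_\nu=\nu\cdot\nabla g$.
By Sard's theorem, for almost every $t$ the set $\Sigma_t=\{f=t\}$ is empty or is
a smooth compact hypersurface of $\real^4$. With $H=\dv\nu$,
$$\Delta f=g_\nu+gH,\qquad
|D^2f|^2=g_\nu^2+2|\nabla_\Sigma g|^2+g^2\Big(\frac13H^2+|B_0|^2\Big).$$
Consequently
$$\frac13(\Delta f)^2+\frac23|D^2f|^2=\Big(g_\nu+\frac{gH}3\Big)^2
+\frac{2g}3\Big[8|\nabla_\Sigma\sqrt g|^2+\Big(\frac23H^2+|B_0|^2\Big)g\Big].$$
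By \eqref{null} and the coarea formula,
\begin{equation}\label{slices}
\int_{\real^4}|\Delta f|^2\,dx\ge\int_\real\bigg[\int_{\Sigma_t}
\frac1g\Big(g_\nu+\frac{gH}3\Big)^2+\frac23\,Q_{\Sigma_t}(\sqrt g)\bigg]dt .
\end{equation}

Define
$$S(t)=-\int_{\{f>t\}}\dv(g^2\nabla f)\,dx .$$
Since $g=O(|x|^{-2})$ at infinity, the divergence theorem shows that $S$ has
compact support and that $S(t)=\int_{\Sigma_t}g^3$ for almost every $t$. In
particular $\int g^4\,dx=\int S\,dt$. The function $\dv(g^2\nabla f)$ vanishes at
the critical points of $f$ and equals $g^2(3g_\nu+gH)$ elsewhere. By the coarea
formula $S$ is therefore absolutely continuous, with
$S'(t)=\int_{\Sigma_t}g(3g_\nu+gH)$. The Cauchy-Schwarz inequality gives
\begin{equation}\label{cs}
S'(t)^2\le9S(t)\int_{\Sigma_t}\frac1g\Big(g_\nu+\frac{gH}3\Big)^2 .
\end{equation}

Write $S=\omega w^3$, where $\omega=2\pi^2$. Inserting \eqref{surface} and
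\eqref{cs} in \eqref{slices}, we obtain
$$\int_{\real^4}|\Delta f|^2\,dx\ge\omega\int_{\{w>0\}}
\Big[w\Big(\frac{dw}{dt}\Big)^2+4w\Big]dt,\qquad
\int_{\real^4}g^4\,dx=\omega\int_\real w^3\,dt .$$
On each component of $\{w>0\}$ change variables by $d\tau=dt/w$. The two integrals
over that component become $\int[(dw/d\tau)^2+4w^2]\,d\tau$ and $\int w^4\,d\tau$.
Since $w$ tends to zero at the ends of the component, its extension by zero lies
in $H^1(\real,d\tau)$, and \eqref{oned} applies. Summing over the components and
using the subadditivity of the square root gives \eqref{sharp}, with
$A_4=16\pi/\sqrt3$.
\end{proof}

\section{Extremal functions}

We complete the proof of Theorem~\ref{main}. For $n=4$ one may take
$f_0=\frac12\arctan|x|^2$. Up to multiples and additive constants, its M\"obius
images are exactly the functions listed in the theorem, including
\eqref{bipolar}. So in every dimension the listed functions give equality.
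Conversely, let $f\in\HH$ give equality, and normalize $v=\nabla f$ by
$\|v\|_q=1$.

\step{1} \emph{Regularity.}
The Euler-Lagrange equation is
\begin{equation}\label{EL}
\Delta^2f=-\dv(Vv),\qquad V=A_n|v|^{q-2}\in L^{n/2}.
\end{equation}
Thus $v=\mathcal K(Vv)$, where $\mathcal K=(-\Delta)^{-1}\nabla\Delta^{-1}\dv$.
For $q\le s<\infty$ the operator $\mathcal K$ maps $L^{ns/(n+2s)}$ to $L^s$, by
the Calder\'on-Zygmund and Hardy-Littlewood-Sobolev inequalities. Let $V_L$ be the
restriction of $V$ to the set where $|v|>L$ or $|x|>L$. For large $L$ the map
$u\mapsto\mathcal K(V_Lu)$ has norm less than one on both $L^q$ and $L^s$, while
$\mathcal K((V-V_L)v)\in L^q\cap L^s$. A Neumann series shows that $v\in L^s$.

Since $s$ is arbitrary, elliptic regularity gives $v\in C^{1,\alpha}_{\rm loc}$.
Schauder estimates for \eqref{EL} then show that $f$ is smooth where $v\ne0$. For
$n=4$ the nonlinearity is a polynomial, so $f$ is smooth everywhere, and it is
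real analytic by \cite{Mo}. In that case the composition of $f$ with the inversion
is also extremal, so $f$ is smooth on $S^4$.

\step{2} \emph{The case $n\ge5$.}
By \eqref{defect} and \eqref{five}, equality forces $z=0$ and $N=0$ on the open
set $\{g>0\}$. There $\nabla g$ is parallel to $\nu$, and
$$D\nu=g^{-1}P\,Dv=kP$$
for a smooth function $k$. The symmetry of $\partial_l\partial_j\nu_i$ in $j$ and
$l$ gives
$$(\partial_lk+k^2\nu_l)P_{ij}=(\partial_jk+k^2\nu_j)P_{il}.$$
Since $P$ has rank at least two, $\nabla k=-k^2\nu$. Hence on a component
$\mathcal O$ of $\{g>0\}$ the function $k$ vanishes either identically or nowhere.
In the first case $\nu$ is constant. In the second case $D(\nu/k)=I$, so
$\nu=k(x-x_0)$ for some point $x_0$.

Accordingly, $g$ is locally constant in $\mathcal O$ along a family of parallel
hyperplanes or of concentric spheres. Suppose that one of these surfaces meets
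$\mathcal O$ at $x$. The set of its points which lie in $\mathcal O$ and satisfy
$g=g(x)$ is open, and it is closed because $g$ is continuous and $g(x)>0$. So it
is the whole surface. Hyperplanes are therefore excluded by $g\in L^q$, and
$v\mathbf 1_{\mathcal O}$ is a radial field about $x_0$.

Let $v_j$ be the restrictions of $v$ to the components of $\{g>0\}$, extended by
zero. Each $v_j$ is locally Lipschitz. Almost everywhere, its derivative equals
$Dv$ on the component and zero elsewhere. So $v_j$ is a gradient in $\D^2$, and by
\eqref{sharp} and \eqref{null}
$$A_n\sum_j\|v_j\|_q^2\le\sum_j\|Dv_j\|_2^2\le\|Dv\|_2^2
=A_n\Big(\sum_j\|v_j\|_q^q\Big)^{2/q}.$$
As $q>2$, there is only one component. Thus $f$ is radial about $x_0$, and Step~1
of Section~1 identifies it.

\step{3} \emph{The case $n=4$.}
Since $f$ is smooth on $S^4$, the proof in Section~3 applies to $f$ itself.
Equality must hold in \eqref{surface} and \eqref{cs} for almost every $t$ in the
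range of $f$. Choose an open interval $J$ of regular values in this range, with
$f(\infty)\notin J$, and give $f^{-1}(J)$ the metric $G=g^2\,dx^2$. In this metric
the gradient of $f$ has length one, so $G=dt^2+G_t$ along its flow. The mean
curvature of $\Sigma_t$ with respect to $G$ is
$$\Delta_Gf=g^{-4}\dv(g^2\nabla f)=g^{-2}(3g_\nu+gH).$$
Equality in \eqref{cs} says that this is constant on $\Sigma_t$. Equality in
\eqref{surface} says that $\Sigma_t$ is connected and totally umbilic, and that
$G_t$ is round. By continuity these statements hold for all $t\in J$.

It follows that $\partial_tG_t$ is a function of $t$ times $G_t$, and so
$G=dt^2+\rho(t)^2G_{S^3}$. There is thus a conformal map $m$ from an annulus
centered at the origin onto $f^{-1}(J)$ such that $f\circ m$ is radial. By
Liouville's theorem $m$ is the restriction of a M\"obius transformation. Then
$f\circ m$ is an extremal on $\real^4$, hence real analytic, and so it is radial
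everywhere. Step~1 of Section~1 now completes the proof of Theorem~\ref{main}.
\qed

\begin{rem}
The best constant in \eqref{problem} for $n=3$ is not determined here. Nor do we
treat the weighted inequalities that lie between Theorem~\ref{thmA} and
Theorem~\ref{main}, or decide whether Corollary~\ref{cor1} holds for some $p>p_n$.
\end{rem}

\begin{thebibliography}{99}

\bibitem{Au1} T. Aubin, \emph{Probl\`emes isop\'erim\'etriques et espaces de
Sobolev}, J. Differential Geom. \textbf{11} (1976), 573--598.

\bibitem{Au2} T. Aubin, \emph{\'Equations diff\'erentielles non lin\'eaires et
probl\`eme de Yamabe concernant la courbure scalaire}, J. Math. Pures Appl.
\textbf{55} (1976), 269--296.

\bibitem{Be} W. Beckner, \emph{Weighted inequalities and Stein-Weiss potentials},
Forum Math. \textbf{20} (2008), 587--606; arXiv:math/0607309.

\bibitem{Br} Y. Brenier, \emph{Polar factorization and monotone rearrangement of
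vector-valued functions}, Comm. Pure Appl. Math. \textbf{44} (1991), 375--417.

\bibitem{CNV} D. Cordero-Erausquin, B. Nazaret and C. Villani, \emph{A
mass-transportation approach to sharp Sobolev and Gagliardo-Nirenberg
inequalities}, Adv. Math. \textbf{182} (2004), 307--332.

\bibitem{FL} R. L. Frank and E. H. Lieb, \emph{A new, rearrangement-free proof of
the sharp Hardy-Littlewood-Sobolev inequality}, Oper. Theory Adv. Appl.
\textbf{219} (2012), 55--67; arXiv:1010.5821.

\bibitem{He} J. Hersch, \emph{Quatre propri\'et\'es isop\'erim\'etriques de
membranes sph\'eriques homog\`enes}, C. R. Acad. Sci. Paris S\'er. A \textbf{270}
(1970), 1645--1648.

\bibitem{LY} P. Li and S.-T. Yau, \emph{A new conformal invariant and its
applications to the Willmore conjecture and the first eigenvalue of compact
surfaces}, Invent. Math. \textbf{69} (1982), 269--291.

\bibitem{Lieb} E. H. Lieb, \emph{Sharp constants in the Hardy-Littlewood-Sobolev
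and related inequalities}, Ann. of Math. \textbf{118} (1983), 349--374.

\bibitem{Lin} C.-S. Lin, \emph{Interpolation inequalities with weights}, Comm.
Partial Differential Equations \textbf{11} (1986), 1515--1538.

\bibitem{Mc1} R. J. McCann, \emph{Existence and uniqueness of monotone
measure-preserving maps}, Duke Math. J. \textbf{80} (1995), 309--323.

\bibitem{Mc2} R. J. McCann, \emph{A convexity principle for interacting gases},
Adv. Math. \textbf{128} (1997), 153--179.

\bibitem{Mo} C. B. Morrey, \emph{On the analyticity of the solutions of analytic
non-linear elliptic systems of partial differential equations I}, Amer. J. Math.
\textbf{80} (1958), 198--218.

\bibitem{Seo} J. Seo, \emph{Sharp Dirac-Sobolev inequalities in low dimensions},
arXiv:2611.37607 (2026).

\bibitem{Se} D. Serre, \emph{Divergence-free positive symmetric tensors and fluid
dynamics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{35} (2018),
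1209--1234.

\bibitem{SN} B. Sz.-Nagy, \emph{\"Uber Integralungleichungen zwischen einer
Funktion und ihrer Ableitung}, Acta Sci. Math. (Szeged) \textbf{10} (1941),
64--74.

\bibitem{T1} G. Talenti, \emph{Best constant in Sobolev inequality}, Ann. Mat.
Pura Appl. \textbf{110} (1976), 353--372.

\bibitem{T2} G. Talenti, \emph{Elliptic equations and rearrangements}, Ann. Scuola
Norm. Sup. Pisa Cl. Sci. \textbf{3} (1976), 697--718.

\bibitem{TZ} A. Tertikas and N. B. Zographopoulos, \emph{Best constants in the
Hardy-Rellich inequalities and related improvements}, Adv. Math. \textbf{209}
(2007), 407--459.

\end{thebibliography}

\end{document}
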